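# Strongly dependent formally real fields are almost real closed

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guingona proved that dp-small ordered fields are real closed. Jahnke, Simon and Walsberg then classified the dp-minimal ordered fields, and Johnson's work settles the case of finite dp-rank. We remove the bound on the rank: every strongly dependent formally real field has a henselian valuation with real closed residue field. No assumption is made on any ordering. This proves a conjecture of Krapp, Kuhlmann and Lehéricy, and the formally real case of Shelah's conjecture on strongly dependent fields. We also prove the henselianity conjecture for bounded NIP fields. Both results come from a splitting theorem for unit groups of semilocal rings, which assumes only that one family of sets has finite VC-dimension.

## 1. Introduction

A field is *formally real* if it admits an ordering. It is *almost real closed* [DF] if it has a henselian valuation, possibly trivial, with real closed residue field. Recall the implications

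$$\text{dp-small}\Rightarrow\text{dp-minimal}\Rightarrow\text{finite dp-rank}\Rightarrow\text{strongly dependent}\Rightarrow\text{NIP}.$$

### Previous results

* Guingona [Gui, Theorem 1.7] proved that dp-small ordered fields are real closed.
* Jahnke, Simon and Walsberg [JSW] classified dp-minimal ordered fields. These are all almost real closed. Johnson [J3] classified all dp-minimal fields, and showed that infinite dp-small fields are real closed or algebraically closed.
* Johnson [J2] classified the fields of finite dp-rank and proved that valued fields of finite dp-rank are henselian. It follows that ordered fields of finite dp-rank are almost real closed.
* The *henselianity conjecture* (see [HHJ2]) says that every NIP valued field is henselian. Johnson [J1] proved it in positive characteristic.

Shelah's conjecture for strongly dependent fields (see [Sh2, HHJ1]) predicts that an infinite such field is algebraically closed, real closed, or has a nontrivial henselian valuation. It is known in finite dp-rank [J2] and, by recent work of Johnson and Ye [JY], for strongly dependent stable fields.

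For ordered fields, Krapp, Kuhlmann and Lehéricy conjectured that strong dependence implies almost real closedness [KKL, Conjecture 1.2]. They asked in particular whether a strongly dependent ordered field is real closed if it is archimedean, or dense in its real closure [KKL, Questions 6.1 and 6.2]. To my knowledge, the finite dp-rank case was the best result on these problems.

### New results

**Theorem A.** *For a formally real field $K$, the following are equivalent.*

1. *The pure field $(K,+,\cdot)$ is strongly dependent.*
2. *$K$ has a henselian valuation with real closed residue field and strongly dependent value group.*
3. *For every ordering $<$ of $K$, the structure $(K,+,\cdot,<)$ has finite dp-rank.*

The new content is that (1) implies that $K$ is almost real closed. The rest follows from known transfer theorems. The result is stronger than the conjecture of [KKL], since (1) does not mention an ordering.

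**Corollary B.** *Let $K$ be a strongly dependent field and let $<$ be any ordering of $K$. Then $K$ is real closed in each of the following cases:*

* (a) *every positive element has an $n$-th root for every $n\ge1$;*
* (b) *$K$ is dense in its real closure, for example because $<$ is archimedean.*

Part (b) answers both questions of [KKL]. Part (a) generalizes Guingona's theorem, since dp-small ordered fields satisfy (a) by [Gui, Theorem 1.6(2)].

A field is *bounded* if it has only finitely many separable extensions of each degree.

**Theorem C.** *An NIP valued field $(K,v)$, with residue field $Kv$, is henselian in each of the following cases.*

1. *There is a prime $p\ne\operatorname{char}Kv$ such that $L^\times/L^{\times p}$ is finite for every finite Galois extension $L/K$ containing a primitive $p$-th root of unity. This holds whenever $K$ is bounded.*
2. *The field $K$ is strongly dependent, and some finite extension of $Kv$ contains a primitive $p$-th root of unity for infinitely many primes $p$.*

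We also show that every bounded formally real NIP field is almost real closed (Theorem 6.1). We do not settle the case of arbitrary NIP ordered fields, or of arbitrary strongly dependent fields.

The main tool is the following theorem.

**Theorem D.** *Let $R$ be a commutative ring with finitely many maximal ideals, each with infinite residue field. Let $J$ be its Jacobson radical, and let $N$ be a subgroup of finite index in $1+J$. Suppose that the family of sets*

$$\{x\in R: ax+b\in N\}\qquad(a,b\in R)$$

*has finite VC-dimension. Then the surjection $R^\times/N\to(R/J)^\times$ has a section that is a group homomorphism.*

We apply this to the intersection $R$ of two incomparable valuation rings, taking for $N$ the group of $p$-th powers in $1+J$. A splitting then produces a $p$-th root of unity whose residue is nontrivial at one valuation and trivial at the other. This is impossible away from residue characteristic $p$.

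Three ideas come from earlier work. Intersections of two valuation rings are used in Johnson's Artin–Schreier argument [J1]. Invariant measures are used by Dupont, Hasson and Kuhlmann [DHK] to study multiplicative subgroups of finite index in NIP fields. The natural valuation of a saturated ordered field is treated as an externally definable set in [JSW].

## 2. Conventions and quoted facts

"Definable" allows parameters. We write $L^{\times p}$ for the group of nonzero $p$-th powers in $L$.

A theory is *strongly dependent* if there are no formulas $\varphi_i(x,y_i)$ and parameters $b_{i,j}$ ($i,j<\omega$), with $x$ a finite tuple, such that for every $\eta:\omega\to\omega$ the set

$$\{\varphi_i(x,b_{i,\eta(i)}):i<\omega\}\cup\{\neg\varphi_i(x,b_{i,j}):i<\omega,\ j\neq\eta(i)\}$$

is consistent. It is equivalent to require this only for a single variable $x$ [Sh2]. Strong dependence and NIP pass to interpretable structures.

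**Fact 2.1** (Sauer–Shelah; see [Sim, Chapter 6]). A family of VC-dimension at most $d$ cuts out at most $(n+1)^d$ subsets of any set with at most $n$ elements.

**Fact 2.2** (Shelah [Sh1]). The expansion of an NIP structure by all externally definable sets is NIP.

By compactness, the union of a chain of uniformly definable sets is externally definable. In particular, every coarsening $\mathcal O'=\bigcup_{a\in\mathcal O'}a\mathcal O$ of a definable valuation ring $\mathcal O$ is externally definable.

**Fact 2.3** ([EP, §§3.1, 3.2, 4.1]).

* (a) Let $\mathcal O_1,\dots,\mathcal O_n$ be pairwise incomparable valuation rings of a field, with maximal ideals $\mathfrak m_i$ and residue fields $k_i$. Put $R=\bigcap_i\mathcal O_i$. The maximal ideals of $R$ are the ideals $\mathfrak m_i\cap R$, the corresponding localizations are the $\mathcal O_i$, and $R\to\prod_i k_i$ is surjective.
* (b) A valuation ring $\mathcal O$ of $K$ has finitely many extensions to a finite extension $L$ of $K$. They are pairwise incomparable, and their intersection is the integral closure of $\mathcal O$ in $L$.
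* (c) If $\mathcal O$ is not henselian, it has at least two extensions to some finite Galois extension of $K$, and hence to every larger one.

The next lemma is known; see [KS, CKS]. We include its short proof.

**Lemma 2.4.** *If $L$ is a strongly dependent field, then $L^\times/L^{\times p}$ is finite for all but finitely many primes $p$.*

*Proof.* Suppose that the quotient is infinite for distinct primes $p_0,p_1,\dots$. For each $i$, choose elements $b_{i,j}$ ($j<\omega$) in distinct cosets of $L^{\times p_i}$.

Fix $\eta$ and $n$. For $i<n$, choose an integer $m_i$ that is $1$ modulo $p_i$ and $0$ modulo each $p_l$ with $l<n$ and $l\ne i$. Then $\prod_{l<n}b_{l,\eta(l)}^{m_l}$ lies in $b_{i,\eta(i)}L^{\times p_i}$ for every $i<n$. By compactness, the formulas $x\in yL^{\times p_i}$ contradict strong dependence. ∎

## 3. Proof of the splitting theorem

Let $R$, $J$ and $N$ be as in Theorem D. Put

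$$k=R/J,\qquad B=R^\times/N,\qquad C=(1+J)/N.$$

Write $a\mapsto\bar a$ for reduction modulo $J$, and $\chi:R^\times\to B$ for the quotient map. An element $a\in R$ is a unit exactly when $\bar a$ is a unit. So there is an exact sequence of abelian groups

$$1\to C\to B\to k^\times\to1,$$

in which $C$ is finite.

Let $\mathcal S$ be the family in Theorem D, and let $d$ be its VC-dimension. For $a,b\in R$ and $c\in R^\times$, the set $\{x:ax+b\in cN\}$ also belongs to $\mathcal S$.

The ring $k$ is a finite product of infinite fields $k_i$. Call a subset of $k$ *generic* if it contains a product of cofinite subsets of the $k_i$. The generic sets form a proper filter. This filter contains $k^\times$ and is invariant under the maps $z\mapsto uz+r$ with $u\in k^\times$ and $r\in k$. In particular, finitely many conditions of the form "$uz+r$ is a unit", with $u\in k^\times$, can always be satisfied simultaneously.

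We can therefore fix units $u_0,u_1,\dots$ of $R$ whose pairwise differences are units. Then $u_n/u_m-1$ is a unit whenever $n\neq m$.

We will use the following identity twice. Let $M_u$ denote multiplication by $u$, and let $T_r$ denote translation by $r$. If $u$ and $u-1$ are units, then

$$T_r=M_u\,T_w\,M_u^{-1}\,T_w^{-1},\qquad\text{where } w=\frac{r}{u-1}.\tag{1}$$

### Step 1. A set-theoretic section

Let $G$ be the group of permutations $x\mapsto ux+j$ of $J$, where $u\in R^\times$ and $j\in J$. This group is solvable, hence amenable. Push a left-invariant mean forward along $g\mapsto g(0)$. This gives a $G$-invariant, finitely additive probability measure $\mu$, defined on all subsets of $J$.

**Lemma 3.1.** *If $a,b\in R^\times$ and $\bar a=\bar b$, then $\chi(x+a)=\chi(x+b)$ for $\mu$-almost all $x\in J$.*

*Proof.* The family $\mathcal S_J=\{S\cap J:S\in\mathcal S\}$ is $G$-invariant. The group $G$ acts on it by isometries of the pseudometric $\rho(S,S')=\mu(S\triangle S')$.

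This pseudometric space is totally bounded, by Dudley's packing argument [Dud], which we recall. Suppose that $S_1,\dots,S_m$ have pairwise distances at least $\delta>0$. On the finite Boolean algebra they generate, $\mu$ agrees with a finitely supported probability measure. Sample $n=\lfloor2\delta^{-1}\log m\rfloor+1$ points independently from that measure. The probability that two of the sets have the same trace on the sample is at most $m^2e^{-\delta n}<1$. By Fact 2.1,

$$m\le(2\delta^{-1}\log m+2)^d.$$

This bounds $m$ in terms of $\delta$ and $d$.

For $g\in G$, put $\|g\|=\sup_{S\in\mathcal S_J}\rho(gS,S)$. Then $\|gh\|\le\|g\|+\|h\|$, and $\|\cdot\|$ is invariant under inversion and conjugation.

Fix $\delta>0$ and a finite $\delta$-net $S_1,\dots,S_q$ in $\mathcal S_J$. By the pigeonhole principle, there are $n\ne m$ such that, for each $i$, the sets $u_nS_i$ and $u_mS_i$ are within $\delta$ of the same member of the net. Put $u=u_n/u_m$. Then $\rho(uS_i,S_i)\le2\delta$ for all $i$, and so $\|M_u\|\le4\delta$. By (1), $\|T_j\|\le8\delta$ for every $j\in J$. As $\delta$ was arbitrary, $\|T_j\|=0$.

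The function $x\mapsto\chi(x+a)$ on $J$ takes values in the finite set $\chi(a)C$, and its fibres belong to $\mathcal S_J$. Each fibre is invariant under $T_{b-a}$ up to a null set. The lemma follows. ∎

Fix an ultrafilter $\mathcal U$ on $J$ that contains all sets of measure one. For $a\in R^\times$, define

$$F(\bar a)=\lim_{x\to\mathcal U}\chi\!\left(\frac{x+a}{x+1}\right).$$

The limit exists because the function takes values in the finite set $\chi(a)C$. By Lemma 3.1, it depends only on $\bar a$. Thus $F:k^\times\to B$ is a set-theoretic section of $B\to k^\times$.

**Lemma 3.2.** *Let $A\subseteq R^\times$ be finite. Let $s\in k$ be such that $\bar a+s\in k^\times$ for all $a\in A$. Then $s$ has a lift $y\in R$ such that*

$$\chi(a+y)=\chi(a)\,F\!\left(\frac{\bar a+s}{\bar a}\right)\qquad\text{for all }a\in A.$$

*Proof.* Let $y_0$ be any lift of $s$. For $x\in J$, the element $y=y_0/(x+1)$ is also a lift of $s$, and

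$$\frac{a+y}{a}=\frac{x+(1+y_0/a)}{x+1}.$$

Here $1+y_0/a$ is a unit with residue $(\bar a+s)/\bar a$. So for each $a\in A$, the required equality holds for a set of $x$ that belongs to $\mathcal U$. Choose $x$ in the intersection of these finitely many sets. ∎

### Step 2. Holonomies are constant

A *loop based at $t_0$* is a finite sequence $\gamma=(t_0,\dots,t_m)$ in $k$ with $t_m=t_0$. On the generic set

$$D_\gamma=\{z\in k:z+t_i\in k^\times\text{ for all }i\},$$

define

$$h_\gamma(z)=\prod_{i=1}^mF\!\left(\frac{z+t_i}{z+t_{i-1}}\right).$$

The image of this product in $k^\times$ telescopes to $1$, so $h_\gamma(z)\in C$.

A *holonomy* is a finite product of functions $h_\gamma^{\pm1}$. We regard it as a partial function $k\to C$ whose domain is the intersection of the corresponding sets $D_\gamma$.

If $h$ is a holonomy, $u\in k^\times$ and $r\in k$, then $z\mapsto h(uz+r)$ is a holonomy, with domain $\{z:uz+r\in\operatorname{dom}h\}$. To see this, replace each vertex $t$ of each loop by $(t+r)/u$.

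Fix an integer $\ell\geq 1$ with $2^\ell>(\ell+1)^{d|C|}$.

**Lemma 3.3.** *There are no holonomies $h_1,\dots,h_\ell$ and points $z_1,\dots,z_\ell\in k^\times\cap\bigcap_i\operatorname{dom}h_i$ such that*

$$h_i(z_i)\ne1\ \text{ for all } i,\qquad h_i(z_l)=1\ \text{ for all } l<i.$$

*Proof.* Suppose that they exist, and put $Z=\{z_1,\dots,z_\ell\}$. Let $W\subseteq C^Z$ be the set of restrictions $h_\gamma|_Z$, where $\gamma$ ranges over the loops based at $0$ with $Z\subseteq D_\gamma$. The trivial loop shows that $W$ is nonempty, and concatenation shows that it is closed under multiplication. So $W$ is a subgroup of the finite group $C^Z$.

*Lower bound on $|W|$.* Let $\gamma$ be a loop based at an arbitrary point $t$, with $Z\subseteq D_\gamma$. Let $(0,\gamma,0)$ be the loop obtained by adding $0$ at both ends. On $Z$ we have

$$h_{(0,\gamma,0)}=h_\gamma\,h_{(0,t,0)}.$$

Hence $h_\gamma|_Z\in W$. It follows that $W$ contains the restrictions of all the products $\prod_{i\in I}h_i$ with $I\subseteq\{1,\dots,\ell\}$.

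These restrictions are distinct. Indeed, the products for $I\neq I'$ differ at $z_i$, where $i$ is the least element of $I\triangle I'$. So $|W|\ge2^\ell$.

*Upper bound on $|W|$.* Fix a lift $a_z\in R^\times$ of each $z\in Z$. Let $\gamma=(t_0,\dots,t_m)$ be a loop based at $0$ with $Z\subseteq D_\gamma$. Apply Lemma 3.2 successively for $i=1,\dots,m$, with

$$A=\{a_z+y_1+\dots+y_{i-1}:z\in Z\},\qquad s=t_i-t_{i-1},$$

and call the resulting lift $y_i$. The sum $j=y_1+\dots+y_m$ lies in $J$, and $\chi(a_z+j)=\chi(a_z)h_\gamma(z)$. That is,

$$h_\gamma(z)=\chi(ja_z^{-1}+1)\qquad(z\in Z).$$

Identify $Z$ with $\{a_z^{-1}:z\in Z\}$. Then each of the $|C|$ fibres of $h_\gamma|_Z$ is the trace of a member of $\mathcal S$. By Fact 2.1, $|W|\le(\ell+1)^{d|C|}$. This contradicts the choice of $\ell$. ∎

**Lemma 3.4.** *Every holonomy is constant on its domain.*

*Proof.* Say that two holonomies have the same *germ* if they agree on a generic set.

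*(a) A holonomy with trivial germ equals $1$ on its whole domain.*

Suppose that $h=1$ on a generic set $Y\subseteq\operatorname{dom}h$, but $h(w)\neq1$ for some $w\in\operatorname{dom}h$. Choose $z_1,\dots,z_\ell\in k^\times$ successively so that $w+z_l-z_i\in Y$ whenever $l\ne i$. This is possible because each choice is subject to finitely many generic conditions. The holonomies $h_i(z)=h(w+z-z_i)$ then contradict Lemma 3.3.

*(b) There are only finitely many germs.*

Otherwise, choose a finite set of more than $|C|^{\ell-1}$ holonomies with distinct germs. Let $Y$ be the intersection of $k^\times$ with all their domains. This set is generic.

Suppose that $i\le\ell$ and that $z_1,\dots,z_{i-1}\in Y$ have been chosen. By the pigeonhole principle, two of our holonomies agree at these points. Let $h_i$ be their quotient. Its germ is nontrivial, so there is $z_i\in Y$ with $h_i(z_i)\ne1$. After $\ell$ steps we contradict Lemma 3.3.

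*(c) Conclusion.*

The group of maps $z\mapsto uz+r$, with $u\in k^\times$, acts by substitution on the finite set of germs. Two of the maps $M_{\bar u_n}$ must induce the same permutation. So $M_u$ acts trivially for some unit $u$ with $u-1\in k^\times$. By (1), all translations act trivially.

Thus, for every holonomy $h$ and every $r\in k$, the holonomy $h(z+r)/h(z)$ has trivial germ. By (a), $h(z+r)=h(z)$ whenever both sides are defined. ∎

### Step 3. A homomorphic section

For $a,b\in k^\times$, put

$$f(a,b)=\frac{F(a)F(b)}{F(ab)}\in C.$$

This function is symmetric in $a$ and $b$.

For $r\in k$, the holonomy $h_{(0,r,1,0)}/h_{(0,1,0)}$ is the function

$$z\longmapsto f\!\left(\frac{z+r}{z},\frac{z+1}{z+r}\right),$$

defined whenever $z$, $z+r$ and $z+1$ are units. By Lemma 3.4 it has a constant value, which we call $\psi(r)$.

Call a pair $(a,b)$ *admissible* if $a$, $b$, $a-1$, $b-1$ and $ab-1$ are all units. For such a pair, take $z=1/(ab-1)$ and $r=(a-1)/(ab-1)$. Then $z+r=az$ and $z+1=abz$, so

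$$f(a,b)=\psi\!\left(\frac{a-1}{ab-1}\right).\tag{2}$$

Moreover, $1-r=a(b-1)/(ab-1)$. Hence $r$ belongs to the generic set

$$\Omega=\{r\in k:\ r\in k^\times,\ 1-r\in k^\times\}.$$

Now let $r,r'\in\Omega$ be such that $1-r-r'$ is a unit. Put $a=(1-r)/r'$ and $b=(1-r')/r$. Then

$$a-1=\frac{1-r-r'}{r'},\qquad b-1=\frac{1-r-r'}{r},\qquad ab-1=\frac{1-r-r'}{rr'}.$$

So $(a,b)$ is admissible, and (2) gives

$$\psi(r)=f(a,b)=f(b,a)=\psi(r').$$

For any $r_1,r_2\in\Omega$, there is $r'\in\Omega$ such that $1-r_1-r'$ and $1-r_2-r'$ are both units. Therefore $\psi$ has a constant value $\kappa$ on $\Omega$. We have proved that

$$F(a)F(b)=\kappa F(ab)\qquad\text{for every admissible pair }(a,b).\tag{3}$$

For $e\in k^\times$, define

$$\sigma(e)=F(ea)/F(a),$$

where $a\in k^\times$ is any element such that $a-1$ and $ea-1$ are units.

To see that this is well defined, let $a$ and $a'$ be two such elements. Choose $w\in k^\times$ such that $w-1$, $ew-1$, $w-a$ and $w-a'$ are units. The pairs $(a,w/a)$ and $(ea,w/a)$ are admissible, so (3) gives

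$$F(ea)/F(a)=F(ew)/F(w).$$

The same equality holds with $a'$ in place of $a$.

The image of $\sigma(e)$ in $k^\times$ is $e$. Finally, given $e,e'\in k^\times$, choose $a\in k^\times$ such that $a-1$, $e'a-1$ and $ee'a-1$ are units. Then

$$\sigma(ee')=\frac{F(ee'a)}{F(e'a)}\cdot\frac{F(e'a)}{F(a)}=\sigma(e)\sigma(e').$$

So $\sigma$ is a homomorphic section. This proves Theorem D. ∎

## 4. Henselianity

**Proposition 4.1.** *Let $\mathcal O_1,\mathcal O_2$ be incomparable valuation rings of a field $L$, with infinite residue fields $k_1,k_2$. Suppose that $(L,\mathcal O_1,\mathcal O_2)$ is NIP. Let $p\ne\operatorname{char}k_2$ be a prime such that $k_1$ contains a primitive $p$-th root of unity $\zeta$. Then $L^\times/L^{\times p}$ is infinite.*

*Proof.* Suppose that it is finite. Let $R=\mathcal O_1\cap\mathcal O_2$, with Jacobson radical $J$. By Fact 2.3(a), $J=\mathfrak m_1\cap\mathfrak m_2$ and $R/J=k_1\times k_2$. Put $U=1+J$ and $N=\{u^p:u\in U\}$.

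We check that $N$ has finite index in $U$. The group $U/(U\cap L^{\times p})$ embeds in $L^\times/L^{\times p}$, so it is finite. Let $V=\{y\in L^\times:y^p\in U\}$. Then $V\subseteq R^\times$, and $V/U$ embeds in the $p$-torsion subgroup of $k_1^\times\times k_2^\times$, which is finite. The $p$-th power map induces a surjection $V/U\to(U\cap L^{\times p})/N$. Hence $U/N$ is finite.

The sets $R$ and $N$ are definable, so NIP gives the VC hypothesis of Theorem D. Let $\sigma$ be a homomorphic section, and write $\sigma((\zeta,1))=yN$. Since $(\zeta,1)^p=1$, we have $y^p=u^p$ for some $u\in U$.

The element $\omega=y/u$ satisfies $\omega^p=1$ and has residue $(\zeta,1)$. In particular $\omega\neq1$, so

$$1+\omega+\dots+\omega^{p-1}=0.$$

Reducing modulo $\mathfrak m_2$ gives $p=0$ in $k_2$, a contradiction. ∎

The following lemma is standard.

**Lemma 4.2.** *Let $(K,\mathcal O)$ be an NIP valued field, and let $\mathcal O_1,\dots,\mathcal O_n$ be all the extensions of $\mathcal O$ to a finite extension $L$. Then $(L,\mathcal O_1,\dots,\mathcal O_n)$ is NIP.*

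*Proof.* Interpret $L$ in $K$ by choosing a basis. By Fact 2.3(b), $A=\bigcap_i\mathcal O_i$ is the integral closure of $\mathcal O$. It is definable, since it consists of the elements whose characteristic polynomial over $K$ has coefficients in $\mathcal O$. Hence its Jacobson radical $J$ is definable.

By Fact 2.3(a), there is $c_i\in A$ with residue $1$ at $\mathcal O_i$ and residue $0$ at the other extensions. Then $\mathfrak m_i\cap A=\{x\in A:c_ix\in J\}$ is definable. So is the localization of $A$ at this ideal, which is $\mathcal O_i$. ∎

**Proof of Theorem C.** Suppose that $v$ is not henselian.

*Case (2).* The hypothesis forces $Kv$ to be infinite. The roots of unity in the hypothesis generate a finite extension of $Kv$. This extension is generated by one primitive $m$-th root of unity, for some $m$ invertible in $Kv$.

Choose a finite Galois extension $L/K$ that contains a primitive $m$-th root of unity and carries two distinct extensions $\mathcal O_1,\mathcal O_2$ of $v$. The residue field of $\mathcal O_1$ contains a primitive $p$-th root of unity for infinitely many primes $p$, all different from $\operatorname{char}Kv$.

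By Lemma 4.2 and Proposition 4.1, $L^\times/L^{\times p}$ is infinite for all these primes. But $L$ is interpretable in $K$, so it is strongly dependent. This contradicts Lemma 2.4.

*Case (1).* Choose a finite Galois extension $L/K$ that contains a primitive $p$-th root of unity and carries two distinct extensions $\mathcal O_1,\mathcal O_2$ of $v$. If $Kv$ is infinite, Lemma 4.2 and Proposition 4.1 give a contradiction at once. In general we pass to coarsenings, as follows.

Let $\mathcal O'=\{xy:x\in\mathcal O_1,\ y\in\mathcal O_2\}$. This is the smallest common coarsening of $\mathcal O_1$ and $\mathcal O_2$. Let $E$ be its residue field. The images $V_1,V_2$ of $\mathcal O_1,\mathcal O_2$ in $E$ are proper valuation rings, and $V_1\cdot V_2=E$. By Lemma 4.2 and Fact 2.2, the structure $(E,V_1,V_2)$ is NIP.

The prime $p$ is a unit in both $V_i$, and $E$ contains a primitive $p$-th root of unity. Also, $E^\times/E^{\times p}$ is finite. Indeed, it is a quotient of $\mathcal O'^\times/\mathcal O'^{\times p}$, which embeds in $L^\times/L^{\times p}$.

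All these properties persist when we replace $(E,V_1,V_2)$ by an $\aleph_1$-saturated elementary extension. Both value groups are then nonarchimedean, so there are valuation rings $V_i'$ with $V_i\subsetneq V_i'\subsetneq E$.

The rings $V_1'$ and $V_2'$ are incomparable, since $V_1'\cdot V_2'=E$. Their residue fields carry nontrivial valuations, so they are infinite. By Fact 2.2, $(E,V_1',V_2')$ is NIP. This contradicts Proposition 4.1.

Finally, a finite separable extension of a bounded field is bounded. By Kummer theory, bounded fields therefore satisfy the hypothesis of (1). ∎

## 5. Real places of NIP fields

In this section we obtain an NIP valuation from the pure field structure, without assuming that any ordering is definable.

Let $K$ be formally real. For an ordering $P$ of $K$, let $\mathcal O_P$ be the convex hull of $\mathbb Z$, and let $\lambda_P:\mathcal O_P\to\mathbb R$ be the standard part map. Then $\mathcal O_P$ is a valuation ring, and $\lambda_P$ is a weakly order-preserving ring homomorphism whose kernel is the maximal ideal. Set $\lambda_P(x)=\infty$ for $x\notin\mathcal O_P$, with the convention $|\infty|=+\infty$. Put

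$$\Lambda=\{\lambda_P:P\text{ an ordering of }K\},\qquad H=\bigcap_P\mathcal O_P.$$

**Lemma 5.1.** *If $\lambda_1,\dots,\lambda_n\in\Lambda$ are distinct, then there is $t\in H$ such that the real numbers $\lambda_i(t)$ are distinct.*

*Proof.* For $x\in K$, the elements $1/(1+x^2)$ and $x/(1+x^2)$ lie in $H$. Their images under $\lambda_i$ determine $\lambda_i(x)\in\mathbb R\cup\{\infty\}$. So the restrictions $\lambda_i|_H$ are distinct $\mathbb Q$-linear maps. The lemma follows because a $\mathbb Q$-vector space is not a finite union of proper subspaces. ∎

We use Pourchet's theorem [Pou]: a polynomial in $\mathbb Q[X]$ that is nonnegative on $\mathbb R$ is a sum of five squares in $\mathbb Q[X]$.

**Lemma 5.2.** *If the field $K$ is NIP, then $\Lambda$ is finite.*

*Proof.* Let $\lambda_1,\dots,\lambda_n\in\Lambda$ be distinct. Take $t$ as in Lemma 5.1, and put $r_i=\lambda_i(t)$. Choose disjoint intervals $[a_i,b_i]$ of length at most $1$, with rational endpoints and $a_i<r_i<b_i$. Put $g_i=(X-a_i)(X-b_i)$. Then $g_i\ge-1$ on $\mathbb R$, $g_i\ge0$ outside $[a_i,b_i]$, and $g_i(r_i)<0$.

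Let $I\subseteq\{1,\dots,n\}$. By Weierstrass approximation, there is $f_I\in\mathbb Q[X]$ such that

$$f_I\ge1\text{ on }[a_i,b_i]\ \text{ for }i\in I,\qquad f_I(r_i)^2<-g_i(r_i)\ \text{ for }i\notin I.$$

If $i\in I$, then $f_I^2+g_i$ is nonnegative on $\mathbb R$. So $f_I(t)^2+g_i(t)$ is a sum of five squares in $K$. If $i\notin I$, this element has negative image under $\lambda_i$, so it is not a sum of squares.

Thus the formula "$x+y$ is a sum of five squares" shatters the $n$ elements $g_i(t)$. By NIP, $n$ is bounded. ∎

**Proposition 5.3.** *Let $K$ be an $\aleph_1$-saturated formally real NIP field, and let $P$ be any ordering of $K$. Then $(K,\mathcal O_P)$ is NIP and has residue field $\mathbb R$.*

*Proof.* By Lemma 5.2, we can list $\Lambda$ without repetition as $\lambda_1,\dots,\lambda_n$, with $\lambda_1=\lambda_P$. Take $t$ as in Lemma 5.1, and put $r_i=\lambda_i(t)$. We claim that, for $h\in H$,

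$$\lambda_P(h)>0\iff h-f(t)\text{ is a sum of squares for some }f\in\mathbb Q[X]\text{ with }f(r_1)>0.\tag{4}$$

If the right side holds, then $\lambda_P(h)\ge f(r_1)>0$. Conversely, suppose that $\lambda_P(h)>0$. By interpolation and a small perturbation of the coefficients, there is $f\in\mathbb Q[X]$ with $f(r_1)>0$ and $f(r_i)<\lambda_i(h)$ for all $i$. Then $h-f(t)$ is positive in every ordering of $K$. By Artin's theorem, it is a sum of squares. This proves (4).

The right side of (4) is a countable disjunction of formulas over $t$. Apply it to

$$h=\frac1{1+x^2}-\frac15\qquad\text{and}\qquad h=\frac12-\frac1{1+x^2}.$$

We see that each of the sets

$$\{x:|\lambda_P(x)|<2\},\qquad\{x:|\lambda_P(x)|>1\}$$

is a countable union of definable sets. Together they cover $K$. By saturation, finitely many of these definable sets already cover $K$. Let $D$ be the union of those among them that come from the first set. Then $D$ is definable, and

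$$\{x:|\lambda_P(x)|\le1\}\subseteq D\subseteq\{x:|\lambda_P(x)|<2\}.$$

The sets $2^mD$ ($m<\omega$) form an increasing chain of uniformly definable sets with union $\mathcal O_P$. By Fact 2.2, $(K,\mathcal O_P)$ is NIP.

Finally, let $r\in\mathbb R$. Choose rationals $q_m$ with $|q_m-r|<2^{-m}$. Each set $q_m+2^{-m}D$ contains all rationals sufficiently close to $r$. By saturation, these sets have a common element $x$, and then $\lambda_P(x)=r$. So the residue field is $\mathbb R$. ∎

## 6. Formally real fields

**Theorem 6.1.** *Let $K$ be a formally real NIP field. Suppose that, for every finite extension $L$ of every elementary extension of $K$, there is a prime $p$ with $L^\times/L^{\times p}$ finite. Then $K$ is almost real closed.*

*In particular, a formally real field is almost real closed if it is strongly dependent, or if it is bounded and NIP.*

*Proof.* Let $K^*$ be an $\aleph_1$-saturated elementary extension of $K$. It is formally real. Choose an ordering $P$ of $K^*$, and put $\mathcal O=\mathcal O_P$. By Proposition 5.3, $(K^*,\mathcal O)$ is NIP with residue field $\mathbb R$.

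Suppose that $\mathcal O$ is not henselian. Choose a finite Galois extension $L/K^*$ that contains $\sqrt{-1}$ and carries two distinct extensions of $\mathcal O$. Both have residue field $\mathbb C$. By Lemma 4.2 and Proposition 4.1, $L^\times/L^{\times p}$ is infinite for every prime $p$. This contradicts the hypothesis. So $\mathcal O$ is henselian.

The field $K$ is relatively algebraically closed in $K^*$. Hence the roots supplied by Hensel's lemma for polynomials over $\mathcal O\cap K$ lie in $K$. So $\mathcal O\cap K$ is henselian.

Let $k_0\subseteq\mathbb R$ be its residue field, and let $\alpha\in\mathbb R$ be algebraic over $k_0$. Lift the minimal polynomial of $\alpha$ to a monic polynomial over $\mathcal O\cap K$. By Hensel's lemma, the lift has a root in $\mathcal O$ with residue $\alpha$. This root lies in $K$, so $\alpha\in k_0$. Thus $k_0$ is relatively algebraically closed in $\mathbb R$, and is therefore real closed.

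Strongly dependent fields satisfy the hypothesis by Lemma 2.4. Bounded fields satisfy it with $p=2$, because boundedness passes to elementary extensions and to finite extensions. ∎

To finish, we quote three known results.

**Fact 6.2.**

* (a) (Halevi–Hasson [HH].) If $K$ is a strongly dependent field and $v$ is a henselian valuation on $K$, then $(K,v)$ is strongly dependent. Also, every strongly dependent ordered abelian group has finite dp-rank.
* (b) Consider a henselian valued field of residue characteristic $0$, equipped with an angular component map. If its residue field and value group are NIP, then so is the whole structure (Delon's theorem; see [Sim, Appendix A]). If they have finite burden, then so does the whole structure (Chernikov [Che, §7]).
* (c) (Adler [Adl].) In an NIP theory, burden equals dp-rank.

**Proof of Theorem A.**

(1)⇒(2). By Theorem 6.1, $K$ has a henselian valuation with real closed residue field. Its value group is strongly dependent by Fact 6.2(a).

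(2)⇒(3). Let $v$ be the given valuation, with value group $\Gamma$, and let $<$ be an ordering of $K$. If $v$ is trivial, then $K$ is real closed and there is nothing to prove.

By Hensel's lemma, a unit with positive residue has an $n$-th root with positive residue for every $n$. So the positive units are exactly the units with positive residue, and they form a divisible group. Therefore $v:K_{>0}\to\Gamma$ has a homomorphic section $s$.

Let $\operatorname{ac}(x)$ be the residue of $x/s(v(x))$. This is an angular component map, and $x>0$ if and only if $\operatorname{ac}(x)>0$. So $<$ is definable in $(K,v,\operatorname{ac})$. By Fact 6.2, this structure is NIP and has finite burden, hence finite dp-rank.

(3)⇒(1). Finite dp-rank implies strong dependence, which passes to reducts. ∎

**Proof of Corollary B.** By Theorem 6.1, $K$ has a henselian valuation $v$ with real closed residue field. Its valuation ring is convex for $<$, and $K$ is real closed provided that the value group is divisible [EP, §4.3].

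Let $a>0$ and $n\ge1$. In either case of the corollary, $K$ contains an element $b$ with $a^{1/n}\le b\le2a^{1/n}$ in the real closure. Then $1\le b^n/a\le2^n$, so $v(a)=n\,v(b)$ by convexity. Thus the value group is divisible. ∎
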